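\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\RR}{RR}
\newcommand{\R}{\mathbb R}
\newcommand{\co}{\mathbb C}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\Hi}{\mathcal H}
\newcommand{\h}{\mathfrak h}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{The Orbit Method\\ near Compact Symplectic Leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
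\maketitle

\begin{abstract}
Let $A_\hbar$ be any finitely presented, flat $*$-deformation of the coordinate algebra of a real affine variety. Let $S$ be a compact, simply connected symplectic leaf which satisfies the hypothesis of the Crainic--M\u{a}rcu\c{t} normal form theorem. For every sufficiently small numerical value of $\hbar$, we classify the irreducible $*$-representations of $A_\hbar$ which obey a fixed norm bound and come close to $S$. They are finite dimensional, and they correspond one to one with the leaves near $S$ that satisfy a Bohr--Sommerfeld condition. Each gives a direct summand of the C*-completion. Their dimensions and their pairings with $K$-theory are Riemann--Roch numbers, and their characters converge to Liouville measures. No symmetry and no special form of the relations is assumed.
\end{abstract}

\section{Introduction}

In many examples of quantum spaces, the irreducible representations have turned out to match the symplectic leaves of the classical limit. For Lie algebras this is Kirillov's orbit method \cite{Kir}. It holds for compact quantum groups \cite{Soi} and for quantum flag manifolds \cite{Sto}, and it serves as a guiding principle well beyond these cases \cite{Goo}. In this paper we prove it, near compact leaves, for arbitrary deformations given by generators and relations.

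Our setting is that of Hawkins and Landi \cite{HL}, who treat a finitely presented $*$-algebra as a ``noncommutative real affine variety'' and study its C*-completion. Before analysing the quantum Euclidean spheres, they list what Poisson geometry leads one to expect of a general deformation \cite[\S3]{HL}. One expectation is that, when the leaves are compact, the deformed algebra is a bundle over the leaf space whose fibres quantize the leaves. For the spheres, as for the examples above, such predictions are confirmed by solving the relations with ladder operators. General nonlinear relations have no ladder operators, and it is not even evident that they have any solutions.

We shall show that the expectation is correct near every simply connected leaf covered by the Poisson analogue of the Reeb stability theorem \cite{CM}, provided the leaf space is replaced by its integral points. The precise statement is Theorem~\ref{main}. It includes the singular leaves. In particular, it covers a whole neighbourhood of any point to which Conn's linearization theorem \cite{Conn} applies.

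The general results that precede ours are asymptotic. Karasev and Maslov \cite{KM}, Boutet de Monvel and Guillemin \cite{BG} and Fedosov \cite{Fed} construct operators which satisfy the relations up to powers of $\hbar$. Exact classifications have been obtained for special families of relations, as in \cite{KN}. Ioos, Kazhdan and Polterovich \cite{IKP} correct almost representations to exact ones for compact Lie algebras and for the quantum torus. Here the relations are arbitrary, the representations are exact, and we prove that there are no others.

The main tool is a spectral gap. Given two representations, the rescaled commutators with the generators act on the Hilbert--Schmidt operators between them. As $\hbar\to0$ they become a flat connection on the Poisson homotopy bundle of the leaf. The vanishing of the second cohomology of this bundle then gives existence, and its simple connectivity gives completeness. Irreducibility will come from $K$-theory, by the device used in \cite{HL} to recognize generators: a class whose pairing equals $1$ is not divisible.

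\section{Quantized Varieties}

Let $\F$ be the free algebra on $x_1,\dots,x_n$ over the ring of convergent power series in $\hbar$, with the involution that fixes $\hbar$ and the $x_j$. A \emph{quantization} is a quotient $A=\F/I$ by a finitely generated $*$-ideal, such that $A/\hbar A$ is commutative and multiplication by $\hbar$ is injective on $A$. The last condition is flatness.

Choose self-adjoint generators $r_a$ of $I$. Choose also self-adjoint elements $\pi_{jk}=-\pi_{kj}$ of $\F$ with $[x_j,x_k]-i\hbar\pi_{jk}\in I$, and put
\begin{equation}
r_{jk}:=(i\hbar)^{-1}[x_j,x_k]-\pi_{jk}.
\end{equation}
We write $r=(r_{jk},r_a)$ for the whole family. For a small number $\hbar>0$, the relations $r=0$ define a complex $*$-algebra $A_\hbar$. A \emph{representation} of $A_\hbar$ is thus a tuple $X$ of bounded self-adjoint operators on a Hilbert space with $r(X)=0$. It is \emph{bounded by $R$} if all $\norm{X_j}\le R$. Let $\C_R(A_\hbar)$ be the universal C*-algebra for such representations. If the relations force a bound, as they do on a sphere, then for large $R$ this is the full C*-completion.

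A bar will denote the image of an element of $\F$ in $\co[x_1,\dots,x_n]$ at $\hbar=0$. The classical limit is the real variety $M\subset\R^n$ defined by the $\bar r_a$, with the Poisson bracket $\{x_j,x_k\}=\bar\pi_{jk}$. We only use points at which $A/\hbar A$ is smooth of positive dimension. These form a Poisson manifold.

\subsection{Compact Leaves}

Let $S$ be a compact, simply connected symplectic leaf. Its \emph{Poisson homotopy bundle}, when smooth, is the connected and simply connected principal bundle $P\to S$ whose Atiyah algebroid is $T^*M|_S$. Our hypothesis is that of Crainic and M\u{a}rcu\c{t} \cite{CM}:
\begin{equation}\label{hyp}
P\ \text{is a smooth compact manifold and}\ H^2(P,\R)=0 .
\end{equation}
It depends only on the first jet of the bracket along $S$. The structure group $H$ is then compact and connected, and its Lie algebra $\h$ is the isotropy algebra of the leaf.

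There are two extreme cases. If $S$ is a point, \eqref{hyp} says that $\h$ is compact semisimple, and $P=H$. If $S$ is a regular leaf, it says that the cohomology class of the symplectic form is a local diffeomorphism from the leaf space to $H^2(S,\R)$, and $H$ is a torus.

By \eqref{hyp}, the pull-back of $\omega_S$ to $P$ has an invariant primitive. Its values on the generators of $H$ are constant, and they define a central element $\zeta\in\h^*$. We can choose a connection $\theta$ so that the primitive is $\langle\zeta,\theta\rangle$. Indeed, if $\zeta\neq0$ we add a central multiple of a basic form to any connection, and if $\zeta=0$ then $S$ is a point. The main theorem of \cite{CM} now reads as follows. For a small closed ball $B\subset\h^*$ centred at $\zeta$, consider the symplectic manifold
\begin{equation}
N:=P\times B,\qquad \omega=d\langle\eta,\theta\rangle\quad(\eta\in B),
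\end{equation}
with the diagonal action of $H$. Then $N/H$ is Poisson diffeomorphic to a neighbourhood of $S$ in $M$. The leaves in this neighbourhood are the bundles of coadjoint orbits $S_\eta:=P\times_H(H\eta)$, and $S_\zeta=S$.

We fix signs as follows. A line bundle of curvature $-i\omega/\hbar$ is to quantize the bracket of $\omega$ as in \eqref{dirac} below. Weights are regarded as elements of $\h^*$ by means of an invariant inner product, in such a way that the line bundle associated with a character $\chi$ has curvature $-i\,d\langle\chi,\theta\rangle$. For a dominant weight $\mu$, let $U_\mu$ be the irreducible representation of $H$ and let $E_\mu:=P\times_HU_\mu$. For a vector bundle $E$ on $S$, put
\[
\RR(E):=\int_S\ch(E)\Td(S).
\]

One expects one representation for each Bohr--Sommerfeld leaf $S_{\hbar\mu}$. In the regular case, these leaves form a lattice for the integral affine structure of the leaf space \cite{CFM}. We say that a representation $X$ \emph{comes within $\varepsilon$ of $S$} if there are a unit vector $w$ and a point $y\in S$ with $\sum_j\norm{(X_j-y_j)w}^2<\varepsilon^2$.

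\begin{theorem}\label{main}
Let $A$ be a quantization, let $S$ be a compact, simply connected leaf satisfying \eqref{hyp}, and let $R>\max_j\max_S\abs{x_j}$. For every sufficiently small $\rho>0$ there are $\varepsilon,\hbar_0>0$ with the following properties. For $0<\hbar<\hbar_0$, let $\Lambda_\hbar$ be the set of dominant weights of $H$ with $\abs{\hbar\mu-\zeta}\le\rho$.
\begin{enumerate}
\item For each $\mu\in\Lambda_\hbar$ there is an irreducible representation $\psi_\mu$ of $A_\hbar$, bounded by $R$, on a space $V_\mu$ of dimension $\RR(E_\mu)$. These representations are pairwise inequivalent.
\item Every representation which is bounded by $R$ and comes within $\varepsilon$ of $S$ contains some $\psi_\mu$.
\item There is a decomposition
\[
\C_R(A_\hbar)=\bigoplus_{\mu\in\Lambda_\hbar}\End(V_\mu)\ \oplus\ \C',
\]
and no representation of $\C'$ comes within $\varepsilon$ of $S$.
\item If $\hbar\to0$ and $\hbar\mu\to\eta$, then for each $a\in A$ the normalized trace of $\psi_\mu(a)$ converges to the Liouville average of $\bar a$ over $S_\eta$.
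\item Let $e\in\Mat_m(A)$ be an idempotent, and let $E$ be the bundle on $S$ defined by $\bar e$. For $\hbar$ small enough, depending on $e$, and all $\mu\in\Lambda_\hbar$,
\[
\Tr\psi_\mu(e)=\RR(E\otimes E_\mu).
\]
\end{enumerate}
\end{theorem}

Let us look at the lowest dimensional case. Take any self-adjoint noncommutative polynomial $\Xi$ in three variables, with cyclic derivatives $\Xi_1,\Xi_2,\Xi_3$, and impose
\begin{equation}\label{pot}
[x_1,x_2]=i\hbar\,\Xi_3,\qquad [x_2,x_3]=i\hbar\,\Xi_1,\qquad [x_3,x_1]=i\hbar\,\Xi_2 .
\end{equation}
At $\hbar=0$, the relations among these relations are generated by the trivial ones and the Jacobi identity. The latter persists for all $\hbar$, because $\sum_j[x_j,\Xi_j]=0$. Hence \eqref{pot} is flat. The components of the regular level sets of $\bar\Xi$ are leaves. Let $S$ be a spherical one, at which the symplectic area $\alpha$ has nonzero derivative with respect to the level. Then $P=S^3$ and $H$ is a circle. The theorem gives one irreducible Hermitian solution of \eqref{pot} in each dimension $d$ for which $2\pi\hbar d$ is close to $\alpha$. It also says that, within the norm bound, there is no other irreducible solution near $S$, of finite or infinite dimension. At a nondegenerate minimum of $\bar\Xi$ we have $P=H=\mathrm{SU}(2)$, and the dimensions are $1,2,3,\dots$, up to a constant times $\hbar^{-1}$.

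The rest of the paper proves the theorem. The letter $C$ denotes constants that are independent of $\hbar$, of the weights and of the representations. \emph{Negligible} means $O(\hbar^m)$ for every $m$, with the same uniformity.

\subsection{Relations Among the Relations}

Let $\partial_l:\F\to\F\otimes\F$ be the derivation with $\partial_lx_l=1\otimes1$ and $\partial_lx_j=0$ for $j\ne l$. Let $X,X'$ be tuples of bounded self-adjoint operators on spaces $W,W'$. For $u$ in the space $\HS(W',W)$ of Hilbert--Schmidt operators, put
\[
(f\otimes g)\#u:=f(X)\,u\,g(X'),\qquad \delta_ju:=(i\hbar)^{-1}(X_ju-uX'_j).
\]
The $\delta_j$ are skew-adjoint, and for $f\in\F$,
\begin{equation}\label{chain}
f(X)u-uf(X')=i\hbar\sum_l\partial_lf\#\delta_lu .
\end{equation}
We define three operators. They act on elements $u$, on tuples $y=(y_j)$, and on families $\beta=(\beta_{jk},\beta_a)$ with $\beta_{jk}=-\beta_{kj}$. The first two are $(D_0u)_j=\delta_ju$ and
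\[
(D_1y)_{jk}=\delta_jy_k-\delta_ky_j-\sum_l\partial_l\pi_{jk}\#y_l,\qquad
(D_1y)_a=\sum_l\partial_lr_a\#y_l .
\]
If $X=X'$, then $D_1$ is the derivative of $r$ at $X$. If both $X$ and $X'$ are representations, then $D_1D_0=0$ by \eqref{chain}. The third operator, $D_2$, has the components
\begin{subequations}
\begin{gather}
\sum_{\text{cyclic in }jkl}\Bigl(\delta_j\beta_{kl}+\sum_t\partial_t\pi_{kl}\#\beta_{jt}\Bigr)-\sum_ac^a_{jkl}\#\beta_a,\label{s1}\\
\delta_j\beta_a-\sum_t\partial_tr_a\#\beta_{jt}-\sum_bc^b_{ja}\#\beta_b,\label{s2}\\
\sum_a(z_a\otimes1)\#\beta_a-\hbar\sum_{j,k}c_z^{jk}\#\beta_{jk}-\hbar\sum_ac_z^a\#\beta_a .\label{s3}
\end{gather}
\end{subequations}
Here $z$ runs through lifts to $\F$ of a finite generating set of the commutative syzygies $\sum_a\bar z_a\bar r_a=0$. We claim that the coefficients $c\in\F\otimes\F$ can be chosen so that
\begin{equation}\label{bianchi}
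D_2\,r(X)=0\qquad\text{for every tuple }X=X'.
\end{equation}

This is where flatness is used. Work in $\F[\hbar^{-1}]$, with $\beta=r$. By the Jacobi identity and \eqref{chain}, the first sum in \eqref{s1} equals $-\sum_{\text{cyclic}}\sum_t\partial_t\pi_{kl}\#\pi_{jt}$. This lies in $\F$, and a power of $\hbar$ multiplies it into $I$, so it lies in $I$. In the same way, the first two terms of \eqref{s2} give $\sum_t\partial_tr_a\#\pi_{jt}\in I$. Finally, $\sum z_ar_a$ lies in the ideal generated by $\hbar$ and the commutators. It therefore equals $\hbar\sum c^{jk}_z\#r_{jk}+\hbar g$ with $g\in\F$, and again $g\in I$. This proves the claim.

These operators have classical counterparts. Regard the $x_j$ as invariant functions on $N$, and let $\xi_j=\{x_j,\cdot\,\}$. Since $H$ acts freely with moment map $\eta$, the assignment $dx_j\mapsto\xi_j$ identifies the pull-back of $T^*M$ with the tangent bundle of the fibres $P\times\{\eta\}$. Thus the $\xi_j$ span this bundle, and the linear relations among them are spanned by the gradients of the $\bar r_a$. Moreover $[\xi_j,\xi_k]=\sum_l(\partial\bar\pi_{jk}/\partial x_l)\,\xi_l$. We identify $P$ with $P\times\{\zeta\}$. The Liouville form induces a volume form on $P$, which the $\xi_j$ preserve.

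Let $d_0,d_1,d_2$ be obtained from $D_0,D_1,D_2$ by replacing $\delta_j$ with $\xi_j$ and $f\otimes g$ with the function $\bar f\bar g$. The derivation of \eqref{bianchi} works equally well for any tuple of smooth functions on $N$, with Poisson brackets in place of rescaled commutators. Differentiating that identity at the tuple $x$ gives $d_2d_1=0$.

\begin{proposition}\label{exact}
We have $\ker d_1=\operatorname{im}d_0$ and $\ker d_2=\operatorname{im}d_1$. This holds for smooth functions on $N$. On $P$, for functions with values in a Hilbert space, a closed element of Sobolev class $H^1$ has a primitive of class $H^1$.
\end{proposition}

\begin{proof}
The equation $d_1y=0$ says that the $y_j$ are the values on the $\xi_j$ of a closed $1$-form along the fibres. Such a form is exact.

Suppose that $d_2\beta=0$. At a smooth point, the vectors annihilated by all the syzygies $\bar z$ are those in the image of the Jacobian matrix of the $\bar r_a$. This matrix has constant rank. By \eqref{s3}, we can therefore subtract $d_1y$ from $\beta$, where $y$ is a smooth matrix times $(\beta_a)$, so as to make all $\beta_a=0$. Then \eqref{s2} says that the $\beta_{jk}$ are the values of a $2$-form along the fibres, and \eqref{s1} says that this form is closed. It is exact by \eqref{hyp}.

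In both cases Hodge theory on $P$ gives a primitive. It depends smoothly on parameters, and it is of class $H^1$ if the form is square integrable.
\end{proof}

\section{Toeplitz Operators}

\subsection{A Compact Model}

To apply the standard theory of Toeplitz operators, we embed $N$ in a closed manifold.

\begin{proposition}\label{model}
After shrinking $B$, there is a closed symplectic manifold $(Z,\omega)$, fibred over $S$, with an action of $H$ on the fibres and a moment map $\Phi$, such that $\Phi^{-1}(B)=N$ and $\Phi=\eta$ on $N$. There are equivariant line bundles $L_p$ of curvature $-ip\omega$, defined for the multiples $p$ of some integer $p_0$ as powers of $L_{p_0}$, with the following property. Let $p$ be large, let $\mu/p\in B$, and let $E$ be a bundle on $S$. Then $U_\mu^*$ has multiplicity $\RR(E\otimes E_\mu)$ in the index of the spin$^c$ Dirac operator of $Z$ twisted by $L_p\otimes E$.
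\end{proposition}

\begin{proof}
Embed $H_\co$ as a closed subvariety in a representation of $H_\co\times H_\co$. Take its projective closure, and resolve the singularities equivariantly \cite{Kol}. This gives a smooth projective variety $Y$. It has an ample, effective, invariant divisor whose support is $Y\smallsetminus H_\co$: take a large multiple of the hyperplane at infinity and subtract a suitable exceptional divisor. Give the associated line bundle $\ell$ an $H\times H$-invariant metric of positive curvature $\omega_Y$.

The norm of the canonical section attains its maximum on $H_\co$, and both moment maps vanish there. The zero set of the right moment map is connected \cite{Kirw}. Since the right action on $H_\co$ is free, this zero set is a single right orbit. It is also left invariant, so it has the form $gH$ with $g$ central, and it is Lagrangian. By the equivariant Lagrangian neighbourhood theorem, there is $a>0$ such that the set where the right moment map has norm less than $a$ is isomorphic to the corresponding part of $T^*H$.

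The spaces $H^0(Y,\ell^m)$ form an exhaustive multiplicative filtration of $\co[H_\co]=\bigoplus_\mu U_\mu\boxtimes U_\mu^*$. By subdividing the dominant cone into rational simplicial cones, we obtain the following fact:
\begin{equation}\label{gen}
\parbox{0.8\textwidth}{there is a finite set of dominant weights such that every dominant weight $\mu$ is a sum of at most $C\abs\mu$ of its elements.}
\end{equation}
Multiplying highest weight vectors and decreasing $a$, we see that $U_\mu\boxtimes U_\mu^*$ occurs in $H^0(Y,\ell^m)$ whenever $\abs\mu\le am$.

Choose a small rational $t>0$, and a rational central $\zeta'$ with $\abs{\zeta-\zeta'}<ta/2$. Give $Y$ the form $t\omega_Y$, and let $\Psi$ be its left moment map shifted by $\zeta'$. Put $Z=P\times_HY$, with the coupling form $t\omega_Y+d\langle\Psi,\theta\rangle$ and with the right action of $H$. The form is nondegenerate because $\Psi$ is close to $\zeta$. If $B$ has radius less than $ta/2$, the description by $T^*H$ gives $\Phi^{-1}(B)=N$.

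Let $L_p$ be induced by $\ell^{tp}$, twisted by the character $p\zeta'$ on the left and by its inverse on the right. For large $p$, the higher cohomology of $\ell^{tp}$ vanishes. The last assertion is then the multiplicativity of the index in the fibration $Z\to S$ \cite{AS}.
\end{proof}

\subsection{Symbolic Calculus}\label{se:calc}

Write $\hbar^{-1}=p+s$, where $p_0\mid p$ and $0\le s<p_0$. Let $\mathsf D$ be the Dirac operator twisted by $L_p$, for invariant choices of the auxiliary structures. Let $\Hi$ be its kernel and $\Pi$ the projection onto $\Hi$, and put $T(f)=\Pi f\Pi$.

We use the following results of Ma and Marinescu \cite{MM}. For large $p$, the space $\Hi$ is even and $\Spec\mathsf D^2\subset\{0\}\cup[p/C,\infty)$. We have $\norm{T(f)}\to\sup\abs f$. The product $T(f)T(g)$ has a complete expansion $\sum_mp^{-m}T(C_m(f,g))$ in norm, where the $C_m$ are bidifferential operators and $C_0(f,g)=fg$. Finally,
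\begin{equation}\label{dirac}
[T(f),T(g)]=i\hbar\,T(\{f,g\})+O(\hbar^2).
\end{equation}
Since $\dim\Hi$ grows polynomially, an operator on $\Hi$ which is negligible in the operator norm is also negligible in the trace norm.

Let $\T$ be the $*$-algebra of families of operators on $\Hi$, indexed by $\hbar$, which have an expansion $\sum_m\hbar^mT(f_m)$ with $f_m\in C^\infty(Z)[s]$. We call $\sum\hbar^mf_m$ the symbol and $f_0$ the principal symbol. Every symbol occurs, by Borel summation. Let $\T^H$ be the invariant subalgebra. We need three further properties.

First, the generators of $H$, multiplied by $\pm i\hbar$, are elements $\hat\Phi_v\in\T$, whose principal symbols are the components $\Phi_v$ of $\Phi$; compare \cite{Ch}. This follows from the kernel criterion of \cite{MM}. According to it, an operator on $\Hi$ is Toeplitz if its kernel is negligible away from the diagonal and has near the diagonal a Gaussian expansion in which the polynomial coefficient of $p^{-m/2}$ has the parity of $m$. The kernel of $\Pi$ has such an expansion, which may be differentiated \cite{DLM}. By Kostant's formula, the generator divided by $\pm ip$ is $\Phi_v$ plus $p^{-1}$ times the sum of a covariant derivative and a bundle map. This operator commutes with $\Pi$, and it preserves expansions of the stated form.

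Second, let $c_1,\dots,c_k\in\T$ be self-adjoint, with principal symbols $\sigma_j$ independent of $s$. For $f\in C_c^\infty(\R^k)$, put $f(c)=\int\hat f(t)e^{it\cdot c}\,dt$. Then $f(c)\in\T$. Its principal symbol is $f(\sigma)$, and its symbol is supported in $\sigma^{-1}(\operatorname{supp}f)$. Indeed, the differential equation for $e^{it\cdot c}$ has a formal solution $e^{it\cdot\sigma}\sum\hbar^mb_m(t)$, with $b_m$ polynomial in $t$. By the uniform boundedness principle, each remainder in the product expansion is controlled by finitely many derivatives. Duhamel's formula then bounds each remainder for $e^{it\cdot c}$ polynomially in $t$, and we may integrate.

Third, decompose
\[
\Hi=\bigoplus_\mu V_\mu\otimes U_\mu^*,\qquad V_\mu:=(\Hi\otimes U_\mu)^H .
\]
The algebra $\T^H$ acts on each $V_\mu$. Let $\Hi_\rho$ be the sum of the terms with $\abs{\hbar\mu-\zeta}\le\rho$. Put $\Omega:=\sum_v(\hat\Phi_v-\zeta_v)^2$, summed over an orthonormal basis of $\h$. It acts on the term $\mu$ as a scalar $\abs{\hbar\mu-\zeta}^2+O(\hbar)$. Fix $\rho_1$ smaller than the radius of $B$. Multiplying by a cutoff function of $\Omega$, we get
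\begin{equation}\label{local}
\text{if the symbol of $c$ is $O(\hbar^m)$ on $N$, then }\ c|_{\Hi_{\rho_1}}=O(\hbar^m).
\end{equation}
Likewise, the norm of $c|_{\Hi_{\rho_1}}$ is at most the supremum on $N$ of its principal symbol, up to $o(1)$. By Proposition~\ref{model}, $\dim V_\mu=\RR(E_\mu)$ when $\abs{\hbar\mu-\zeta}\le\rho_1$. We take $B$ so small that $\abs{x_j}<R$ on $N$.

\subsection{Approximate Representations}

\begin{proposition}\label{approx}
There are self-adjoint $\hat x_j\in\T^H$, whose principal symbols are independent of $s$ and equal to $x_j$ on $N$, such that $r(\hat x)$ is negligible on $\Hi_{\rho_1}$.
\end{proposition}

\begin{proof}
Extend the $x_j$ to real invariant functions on $Z$, and start from $\hat x_j=T(x_j)$. Then $r(\hat x)$ has entries in $\T^H$, and its symbol is $O(\hbar)$ on $N$.

Suppose that the symbol is $\hbar^m\beta+O(\hbar^{m+1})$ on $N$, with $m\ge1$. By \eqref{bianchi}, $d_2\beta=0$. So $\beta=d_1y$ by Proposition~\ref{exact}, applied to each coefficient in $s$. Since $\beta$ is real and invariant, we can take $y$ real and invariant, and extend it to $Z$. Replacing $\hat x$ by $\hat x-\hbar^mT(y)$ makes the symbol $O(\hbar^{m+1})$ on $N$. We conclude by Borel summation and \eqref{local}.
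\end{proof}

\section{The Spectral Gap}

The idea of proving stability from the vanishing of cohomology in an ultraproduct of Hilbert--Schmidt spaces comes from the work of De Chiffre, Glebsky, Lubotzky and Thom on discrete groups \cite{DGLT}. The operator $\Delta$ below generalizes the almost-Casimir of \cite{IKP}. In our case the algebra itself varies with $\hbar$ and the limiting operators are unbounded, so we must first identify the limit.

\subsection{The Classical Limit of a Bimodule}

Call $(W,X)$ \emph{admissible} if it is a representation bounded by $R$, or if it is $(V_\mu,\hat x)$ with $\abs{\hbar\mu-\zeta}\le\rho_1$. Put $K=\HS(\Hi_{\rho_1},W)$, with $X'=\hat x$, and let
\[
\Delta:=D_0^*D_0=-\sum_j\delta_j^2 .
\]
By \eqref{chain}, up to negligible operators on $K$,
\begin{equation}\label{comm}
[\delta_j,\delta_k]=\sum_l\partial_l\pi_{jk}\#\delta_l,\qquad \sum_l\partial_lr_a\#\delta_l=0 .
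\end{equation}

By a \emph{coefficient} we mean an element of the algebra generated by left multiplications by elements of $\F$, right multiplications by compressions of elements of $\T$, and negligible operators. Each coefficient is uniformly bounded, and its commutator with $\delta_j$ is again a coefficient. An operator has \emph{order at most $m$} if it is a sum of coefficients times words of length at most $m$ in the $\delta_j$. Let $\norm u_m$ be the sum of the norms of all these words applied to $u$.

If $w$ is a word of length at most $m$, then $[\Delta,w]$ has order at most $m+1$ by \eqref{comm}. Also $\sum_j\norm{\delta_jwu}^2=\langle w\Delta u,wu\rangle+\langle[\Delta,w]u,wu\rangle$. As in \cite{Nel}, this gives
\begin{equation}\label{nelson}
\norm u_{m+1}^2\le C_m\bigl(\norm{\Delta u}_m\norm u_m+\norm u_m^2\bigr).
\end{equation}

Now fix a sequence $\hbar\to0$, an admissible $(W,X)$ for each term, and a free ultrafilter. Call a sequence $u\in K$ \emph{regular} if $u\Omega\to0$ and every $\norm u_m$ is bounded. By \eqref{nelson}, the latter condition is equivalent to the boundedness of every $\norm{\Delta^mu}$. Take inner products in the limit along the ultrafilter. Let $\D$ be the space of regular sequences modulo null sequences, and let $\K$ be its completion.

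The inequality $\norm{\delta_ju}^2\le\norm{\Delta u}\norm u$ shows that $\delta_j$ acts on $\D$. A function $f\in C^\infty(Z)$ acts by right multiplication with $T(f)$. Since $uT(f)\Omega\to0$, the compression has no effect in the limit, and we obtain a $*$-representation of the continuous functions on $Z$. The function $\abs{\Phi-\zeta}^2$ acts as zero, so this is a representation of the continuous functions on $P$. Left multiplication by $X_j$ acts as the function $x_j$, because $\hbar\delta_ju\to0$. By \eqref{dirac}, $[\delta_j,f]=\xi_jf$. It now follows from \eqref{comm} that
\[
\nabla_{\sum f_j\xi_j}:=\sum_jf_j\delta_j
\]
is a well defined flat connection on the $C^\infty(P)$-module $\D$.

\begin{proposition}\label{svn}
There are a Hilbert space $\K_0$ and a unitary $\K\cong L^2(P,\K_0)$ under which functions act by multiplication, $\D$ consists of smooth functions, and $\delta_j=\xi_j$. Moreover, $\D$ is dense in the Sobolev space $H^1(P,\K_0)$.
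\end{proposition}

\begin{proof}
We first use Friedrichs' mollifier argument. For $0<t\le1$, the operator $J_t=(1+t\Delta)^{-1}$ preserves $\D$. It is a self-adjoint contraction, it tends strongly to $1$ as $t\to0$, and $\norm{\delta_jJ_t}\le t^{-1/2}$. Let $\Gamma=\sum f_j\delta_j+f_0$, with formal adjoint $\Gamma^\dagger$. The operator $[\Delta,\Gamma]$ is a sum of terms $\delta_jf\delta_k$, $f\delta_j$ and $f$. Hence $[\Gamma,J_t]=tJ_t[\Delta,\Gamma]J_t$ is bounded uniformly in $t$. If $u$ lies in the domain of $(\Gamma^\dagger)^*$, then $J_tu$ lies in the domain of the closure $\bar\Gamma$, and
\begin{equation}\label{fried}
\bar\Gamma J_tu=J_t(\Gamma^\dagger)^*u+[\Gamma,J_t]u
\end{equation}
stays bounded. A closed graph is weakly closed, so $\bar\Gamma=(\Gamma^\dagger)^*$.

For a real vector field $\xi$ on $P$, the operator $\Gamma_\xi=\nabla_\xi+\frac12\operatorname{div}\xi$ is therefore essentially skew-adjoint. Since $[\Gamma_\xi,f]=\xi f$, its unitary group implements the flow of $\xi$. Suppose that $[\xi,\xi']=0$. Then $\Gamma=\Gamma_\xi+i\Gamma_{\xi'}$ satisfies $\norm{\Gamma u}=\norm{\Gamma^\dagger u}$ on $\D$. So $\bar\Gamma$ is normal, and the two unitary groups commute.

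Let $O\subset P$ be a coordinate ball of radius $1$. Identify it with Euclidean space by a radial map which sends the radius $t$ to $\exp(1/(1-t))$ near the boundary. The constant vector fields then extend by zero to commuting smooth vector fields on $P$. The Stone--von Neumann theorem gives $1_O\K\cong L^2(O,\K_O)$. After we absorb the square root of the volume density, elements of $\D$ restrict to smooth functions and $\nabla$ becomes the ordinary derivative. In particular, for $\xi$ compactly supported in $O$, the group generated by $\Gamma_\xi$ is the standard one.

On a component $O''$ of an intersection of two balls, the transition unitary thus commutes with the functions and with the compactly supported flows. These act irreducibly on $L^2(O'')$, so the transition is constant. Hence $\K$ is the space of square integrable sections of a flat Hilbert bundle. This bundle is trivial, because $P$ is simply connected.

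Finally, let $u\in H^1(P,\K_0)$. The vectors $J_tu$ lie in the $H^1$-closure of $\D$. They are bounded in $H^1$ by \eqref{fried}, so $u$ lies in that closure too.
\end{proof}

\subsection{Uniform Estimates}

\begin{proposition}\label{gap}
There are $0<\rho_2<\rho_1$ and $C$ with the following property. For small $\hbar$, every admissible $W$, and $\abs{\hbar\mu-\zeta}\le\rho_2$, the operators on $\HS(V_\mu,W)$ satisfy
\[
\norm y\le C\bigl(\norm{D_0^*y}+\norm{D_1y}\bigr),\qquad
\norm\beta\le C\bigl(\norm{D_1^*\beta}+\norm{D_2\beta}\bigr).
\]
\end{proposition}

\begin{proof}
If the second estimate fails, there is a sequence with $\hbar\to0$, $\hbar\mu\to\zeta$, $\norm\beta=1$, $D_1^*\beta\to0$ and $D_2\beta\to0$. A unit vector in $U_\mu$ embeds $\HS(V_\mu,W)$ in $K$, and then $\beta\Omega\to0$.

We claim that $\norm\beta_1$ is bounded. For the $\beta_a$, this is immediate from \eqref{s2}. For $\beta'=(\beta_{jk})$, consider the operator $\mathsf k=\sum_je_j\wedge\delta_j$ on $\bigwedge\co^n\otimes K$. Up to terms of order zero, $\mathsf k\beta'$ is \eqref{s1} and $\mathsf k^*\beta'$ is $D_1^*\beta$, so both are bounded. The operator $\mathsf k\mathsf k^*+\mathsf k^*\mathsf k-\Delta$ is a combination of the $[\delta_j,\delta_k]$, so it has order at most $1$. Hence $\norm{\beta'}_1^2\le C(1+\norm{\beta'}_1)$, which proves the claim.

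The spectral truncations $1_{[0,t]}(\Delta)\beta$ are regular. They are bounded in $\norm\cdot_1$ uniformly in $t$, and they lie within $Ct^{-1/2}$ of $\beta$. So $\beta$ defines a family of $H^1$ functions on $P$, of $L^2$-norm $1$. Pairing with $\D$ shows that $d_1^*\beta=0$ and $d_2\beta=0$. By Proposition~\ref{exact}, $\beta=d_1y$ with $y$ of class $H^1$. But then $\norm\beta^2=\langle y,d_1^*\beta\rangle=0$, a contradiction.

The first estimate is proved in the same way, with $\mathsf k$ acting in degree $1$.
\end{proof}

\section{Structure and Representations}

\subsection{Existence}

Let $\abs{\hbar\mu-\zeta}\le\rho_2$. Consider the Hermitian tuples $X$ on $V_\mu$ with $\norm{X-\hat x}\le\hbar^2$, all norms being Hilbert--Schmidt. On this ball $D_1$ and $D_2$ vary by $O(\hbar)$. So Proposition~\ref{gap} and \eqref{bianchi} give
\[
\norm{r(X)}\le2C\norm{D_1^*r(X)} .
\]
In other words, wherever the function $X\mapsto\norm{r(X)}$ is positive, its gradient has length at least $1/2C$.

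Minimize $\norm{r(X)}+\norm{X-\hat x}/4C$ over the ball. At a minimum, $\norm{X-\hat x}\le4C\norm{r(\hat x)}$. This is negligible, so the minimum is interior. If $r(X)$ were nonzero there, the gradient would have length at most $1/4C$. Therefore $r(X)=0$. This tuple is the representation $\psi_\mu$. It is bounded by $R$ for small $\hbar$.

From now on we replace $\hat x$ by $\psi_\mu(x)$ on all of these $V_\mu$. The change is invariant and negligible, so everything proved so far remains true.

Let $W$ be a representation bounded by $R$. On $\HS(V_\mu,W)$ we now have $D_1D_0=0$ exactly. The first estimate of Proposition~\ref{gap} gives $\norm{D_0u}\le C\norm{\Delta u}$. Thus, for a uniform $\gamma>0$,
\begin{equation}\label{gap0}
\Spec\Delta\subset\{0\}\cup[\gamma^2,\infty).
\end{equation}
The kernel of $\Delta$ is the space of intertwiners. In particular, every $u$ lies within $\gamma^{-1}\norm{D_0u}$ of an intertwiner.

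\subsection{Completeness}

Fix $0<\rho\le\rho_2$, and suppose that assertion 2 of the theorem fails. Then there is a sequence $\hbar\to0$ of representations $(W,X)$, bounded by $R$, which contain no nonzero $\psi_\mu$ with $\mu\in\Lambda_\hbar$. We may assume that there are unit vectors $w$ and a point $y\in S$ with $(X_j-y_j)w\to0$. We shall construct a nonzero intertwiner from some $V_\mu$ to $W$. This is a contradiction once $\psi_\mu$ is known to be irreducible, which is proved independently in Section~\ref{se:K}.

Let $\lambda(\mu)^2$ be the bottom of the spectrum of $\Delta$ on $\HS(V_\mu,W)$, with $\lambda(\mu)=\infty$ if $V_\mu=0$. We proceed in three steps.

\medskip\noindent\emph{There are weights with $\hbar\mu\to\zeta$ and $\hbar\lambda(\mu)\to0$.}
Take $z\in P$ above $y$, and a function $f_0\ge0$ on $Z$ whose only maximum is at $z$. Let $v$ be a unit eigenvector for the top eigenvalue of $T(f_0)$. Since $T$ is positive and $\norm{T(f_0)}\to f_0(z)$, the states $f\mapsto\langle T(f)v,v\rangle$ converge to evaluation at $z$. Hence $(T(f)-f(z))v\to0$ for every $f$. The rank one operator $u=wv^*$ then satisfies $\hbar^2\langle\Delta u,u\rangle+\langle u\Omega,u\rangle\to0$. Decomposing it under $H$ gives the required weights.

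\medskip\noindent\emph{There are weights with $\hbar\mu\to\zeta$ and $\lambda(\mu)$ bounded.}
Fix a small $0<\kappa<1$. The constants below do not depend on it. Choose $\mu\in\Lambda_\hbar$ to minimize
\[
\lambda(\mu)+\kappa\abs{\mu-\zeta/\hbar},
\]
and write $\lambda=\lambda(\mu)$. By the first step, $\hbar\mu\to\zeta$ and $\hbar\lambda\to0$. Suppose that $\lambda\to\infty$ along a subsequence. Take a unit vector $u$ in the $\mu$-component of $K$ and in the spectral subspace of $\Delta$ for $[\lambda^2,\lambda^2+\hbar^{10}]$. Since $\norm\Delta=O(\hbar^{-2})$, we may treat $u$ as an eigenvector in what follows. We have $\lambda\le\norm{D_0u}\le2\lambda$, and $\norm u_2\le C\lambda^2$ by \eqref{nelson}.

Let $g$ run through the real coordinates of an equivariant embedding of $Z$ in a representation of $H$. Let $G$ be right multiplication by $T(g)$, and put $G_j=[\delta_j,G]$. The vector $Gu$ only has components $\nu$ with $\abs{\nu-\mu}\le C_1$. By minimality, $\lambda(\nu)\ge\lambda-\kappa C_1$ for these $\nu$. So the operator
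\[
\Theta:=\Delta-\lambda^2+2\kappa C_1\lambda
\]
is nonnegative on these components.

We estimate the moments of $\Theta$ in the vector $Gu$. We have $[\Delta,G]=-2\sum_jG_j\delta_j$, up to a term of order zero. The operator $[G,[\Delta,G]]$ is uniformly bounded, since $[G,G_j]=O(\hbar)$ and $\delta_j=O(\hbar^{-1})$. The operator $[\Delta,[\Delta,G]]$ has order at most $2$. Using $2\operatorname{Re}\langle[\Delta,G]u,Gu\rangle=\langle[G,[\Delta,G]]u,u\rangle$, we find
\[
\langle\Theta Gu,Gu\rangle\le C(1+\kappa\lambda),\qquad \norm{\Theta Gu}\le C\lambda,\qquad\norm{\Theta^2Gu}\le C\lambda^2 .
\]
Since $\Theta\ge0$, the Cauchy--Schwarz inequality improves the middle bound:
\[
\norm{\Theta Gu}^4\le\langle\Theta Gu,Gu\rangle\,\langle\Theta^2Gu,\Theta Gu\rangle\le C(1+\kappa\lambda)\lambda^3 .
\]
Now $\Theta Gu=-2\sum G_j\delta_ju+O(1+\kappa\lambda)$, so
\begin{equation}\label{tang}
\Bigl\lVert\sum_jG_j\delta_ju\Bigr\rVert\le\bigl(C\kappa^{1/4}+o(1)\bigr)\lambda .
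\end{equation}
Left and right multiplication by a generator differ by $i\hbar\delta_j$. So the second equation of \eqref{comm} gives
\begin{equation}\label{norml}
\Bigl\lVert\sum_j(\delta_ju)\,T(\partial\bar r_a/\partial x_j)\Bigr\rVert\le C\hbar\norm u_2=o(\lambda).
\end{equation}

At each point of $N$, the vectors $(\xi_jg)_j$ span the tangent space of $M$, and the gradients of the $\bar r_a$ span the normal space. The matrix formed by all these vectors therefore has a smooth left inverse. Quantize this inverse and apply it to \eqref{tang} and \eqref{norml}. By \eqref{local} we obtain
\[
\lambda\le\norm{D_0u}\le(C\kappa^{1/4}+o(1))\lambda .
\]
This is impossible if $\kappa$ is small. Hence $\lambda$ is bounded.

\medskip\noindent\emph{There are weights with $\lambda(\mu)=0$.}
By the second step there is a regular sequence of unit vectors, so $\K_0\ne0$. By Proposition~\ref{svn}, a nonzero constant function can be approximated in $H^1$ by elements of $\D$. So there is a regular sequence $u$ with $\norm u\to1$ and $\lim\norm{D_0u}<\gamma$ along the ultrafilter. Its components outside $\Lambda_\hbar$ tend to zero, because $u\Omega\to0$. Thus $\lambda(\mu)<\gamma$ for some term of the sequence and some $\mu\in\Lambda_\hbar$. By \eqref{gap0}, there is a nonzero intertwiner.

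\subsection{Inequivalence and Characters}

\begin{proposition}\label{commute}
Let $c\in\T^H$. Let $Q:V_\mu\to V_\nu$ be an intertwiner of operator norm at most $1$, with $\hbar\mu$ and $\hbar\nu$ within $\rho_2$ of $\zeta$. Then $cQ-Qc$ is negligible.
\end{proposition}

\begin{proof}
Every smooth invariant function on $N$ has the form $f(x)$ with $f\in C_c^\infty(\R^n)$. By induction on $m$, we find a combination of operators $\hbar^ks^lf(\hat x)$ whose symbol agrees with that of $c$ on $N$ up to $O(\hbar^m)$. This combination commutes with $Q$ exactly, and \eqref{local} applies.
\end{proof}

By the Harish-Chandra isomorphism, there are finitely many central elements of the enveloping algebra of $\h$ whose eigenvalues are integers and separate the irreducible representations of $H$. After multiplication by a power of $\hbar$, they lie in $\T^H$. If there is a nonzero intertwiner $V_\mu\to V_\nu$, Proposition~\ref{commute} shows that their eigenvalues at $\mu$ and $\nu$ differ by less than $1$. Hence
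\begin{equation}\label{disjoint}
\Hom_{A_\hbar}(V_\mu,V_\nu)=0\qquad\text{for }\mu\ne\nu .
\end{equation}

Next, let $\hbar\mu\to\eta$. Any limit point of the normalized traces on $V_\mu$ is a probability measure on $Z/H$. For an invariant polynomial $f$ on $\h^*$, the operator $T(f\circ\Phi)$ equals $f(\hbar\mu)+O(\hbar)$ on $V_\mu$. So the measure is supported on $S_\eta$. By \eqref{dirac}, it annihilates all Poisson brackets, so it is the normalized Liouville measure. This proves assertion 4.

\section{$K$-theory and Irreducibility}\label{se:K}

\subsection{The Index Pairing}

Let $e$ be a smooth self-adjoint idempotent $m\times m$ matrix on $S$, with image $E$, and pull it back to $Z$. We have $T(e)^2-T(e)=O(\hbar)$. The spectral projection $\hat e$ of $T(e)$ near $1$ is therefore given by a convergent binomial series, and it lies in $\Mat_m(\T^H)$. We claim that
\begin{equation}\label{rank}
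\Tr\bigl(\hat e|_{V_\mu\otimes\co^m}\bigr)=\RR(E\otimes E_\mu).
\end{equation}

The operator $\mathsf D'=e\mathsf De+(1-e)\mathsf D(1-e)$ differs from $\mathsf D$ by a uniformly bounded operator, while the gap of $\mathsf D$ grows like $\sqrt p$. Let $\Pi'$ be the spectral projection of $\mathsf D'$ for the middle half of this gap. Then $\Pi'-\Pi=O(p^{-1/2})$. The projection $\Pi'$ commutes with $e$, with $H$ and with the grading. Hence its range is even, and the range of $e\Pi'$ is the equivariant index of $e\mathsf De$. Since $\norm{e\Pi'-\hat e}<1$, formula \eqref{rank} follows from Proposition~\ref{model}.

Now let $e'\in\Mat_m(A)$ be an idempotent. Since $N/H$ retracts onto $S$, the matrix $\bar e'$ is conjugate on $N/H$ to some $e$ as above. Quantizing the conjugating matrix, we see that $\psi_\mu(e')$ is similar to an idempotent within $O(\hbar)$ of $\hat e$. So \eqref{rank} proves assertion 5.

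\subsection{Irreducibility for Characters}

The characters of $H$ form a lattice in the space of central elements of $\h^*$. We can therefore choose, for each $\hbar$, a character $\chi$ with $\abs{\chi-\zeta/\hbar}\le C$. We regard $V_\chi$ as a subspace of $\Hi$. Choose bundles $E,E'$ on $S$ whose difference is the Bott class of a point. Since $E_\chi$ is a line bundle,
\begin{equation}\label{bott}
\RR(E\otimes E_\chi)-\RR(E'\otimes E_\chi)=1 .
\end{equation}
In particular, $V_\chi\ne0$ by \eqref{rank}.

Let $Q$ be the projection onto a subrepresentation of $V_\chi$, and let $\vartheta=\Tr Q/\dim V_\chi$. For $c\in\T$, compress $c$ to $V_\chi$ and put
\[
\tau(c):=\Tr_{V_\chi}\bigl((Q-\vartheta)c\bigr).
\]
We show that $\tau(c)$ is negligible. Suppose that $\tau(c)=O(\hbar^m)$ for every $c\in\T$, as is certainly true for some negative $m$. Averaging $c$ over $H$ does not change $\tau(c)$, so let $c$ be invariant, with principal symbol $f$.

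On $S$, the function $f$ differs from its mean $f_*$ by a divergence. The $\xi_j$ span $TS$ and preserve the volume, so this divergence has the form $\sum_j\{x_j,g_j\}$. Extend the $g_j$ to invariant functions on $Z$. The function $f-f_*-\sum_j\{x_j,g_j\}$ vanishes on the regular level set $\Phi^{-1}(\zeta)=P$. Consequently
\[
c=f_*+\sum_j(i\hbar)^{-1}[\hat x_j,T(g_j)]+\sum_vT(h_v)(\hat\Phi_v-\zeta_v)+\hbar c'
\]
for some functions $h_v$ and some $c'\in\T$. The functional $\tau$ annihilates the constant and the commutators exactly. On $V_\chi$, each $\hat\Phi_v-\zeta_v$ is a scalar of size $O(\hbar)$. So $\tau(c)=O(\hbar^{m+1})$, and induction finishes the argument.

Apply this to the diagonal entries of $\hat e$. By \eqref{rank}, the trace of $(Q\otimes1)\hat e(Q\otimes1)$ equals $\vartheta\RR(E\otimes E_\chi)$ up to a negligible error. By Proposition~\ref{commute}, this operator is idempotent up to a negligible error, so its trace is negligibly close to an integer. The same holds for $E'$. By \eqref{bott}, $\vartheta$ is negligibly close to an integer. Its denominator $\dim V_\chi$ grows only polynomially, so $\vartheta$ is $0$ or $1$ for small $\hbar$. Thus $\psi_\chi$ is irreducible.

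\subsection{Irreducibility for General Weights}

We move from $\chi$ to the other weights by an analogue of the translation functors of Lie theory.

\begin{proposition}
Fix a dominant weight $\varpi$. Let $\hbar$ be small, let $\abs{\hbar\mu-\zeta}\le\rho_2/2$, and let $\nu=\mu+\varpi$. If $\psi_\mu$ is nonzero and irreducible, then so is $\psi_\nu$.
\end{proposition}

\begin{proof}
Put $F=U_\varpi^*$. Then $U_\mu$ occurs exactly once in $F\otimes U_\nu$. Let $\Pi_\mu$ be the projection onto it. The space $V':=(\Hi\otimes F\otimes U_\nu)^H$ is a sum of our representations, and $\Pi_\mu$ cuts out the single copy of $V_\mu$ in it.

Since $H$ acts freely on $N$, there is an equivariant map $u:N\to\Hom(F,\co^m)$ with $u^*u=1$, where $H$ acts trivially on $\co^m$. Extend it to $Z$ and quantize it. Correcting the result order by order, we obtain an invariant element $\hat u\in\T\otimes\Hom(F,\co^m)$ such that $\hat u^*\hat u$ has symbol $1$ on $N$. It defines a map $V'\to V_\nu\otimes\co^m$, which is isometric up to a negligible error. In particular, $V_\nu\ne0$.

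Let $Q$ be the projection onto a subrepresentation of $V_\nu$, and put $Q'=\hat u^*(Q\otimes1)\hat u$. For $c\in\T^H$, the matrix $\hat uc\hat u^*$ has entries in $\T^H$. Apply Proposition~\ref{commute} to these entries, for $c=1$ and for $c=\hat x_j$. It shows that, up to negligible errors, $Q'$ is a projection and commutes with the $\hat x_j$. By \eqref{gap0}, $Q'$ is negligibly close to an intertwiner. By \eqref{disjoint} and Schur's lemma, that intertwiner preserves $V_\mu$ and is scalar on it. The scalar is negligibly close to $0$ or to $1$. Replacing $Q$ by $1-Q$ if necessary, we may assume that
\begin{equation}\label{frob}
\Tr(\Pi_\mu Q')=\Tr_{V_\nu}\bigl(Q\,\Tr_{\co^m}(\hat u\Pi_\mu\hat u^*)\bigr)
\end{equation}
is negligible.

In an orthonormal basis of $F$, the partial trace in \eqref{frob} is the restriction to $V_\nu\subset\Hi\otimes U_\nu$ of
\[
\sum_{a,b}\Bigl(\sum_l\hat u_{la}\hat u_{lb}^*\Bigr)\otimes(\Pi_\mu)_{ab}.
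\]
On $N$, the inner sums have the identity matrix as principal symbol, because $u^*u=1$. So the partial trace equals $\Tr_F\Pi_\mu+O(\hbar)$. By Schur's lemma, $\Tr_F\Pi_\mu$ is the scalar $\dim U_\mu/\dim U_\nu$, which is at least $1/\dim F$. Hence $\Tr Q$ is negligible, and $Q=0$.
\end{proof}

For $\mu\in\Lambda_\hbar$, the weight $\mu-\chi$ is dominant. By \eqref{gen}, we can go from $\chi$ to $\mu$ by steps taken from a fixed finite set, staying within $C\abs{\mu-\chi}$ of $\chi$. If $\rho$ is small enough compared with $\rho_2$, the proposition applies at each step. Its conclusion is exact, so no error accumulates. Thus every $\psi_\mu$ is irreducible. Together with \eqref{disjoint}, this proves assertion 1, and it completes the proof of assertion 2.

For assertion 3, we use the usual construction of Kazhdan projections. The operator $\Delta$ on $\HS(V_\mu,W)=W\otimes V_\mu^*$ is the image of an element of $\C_R(A_\hbar)\otimes\End(V_\mu^*)$. By \eqref{gap0}, the spectral projection of this element at $0$ lies in the same algebra. Its partial trace, multiplied by $\dim V_\mu$, acts in every $W$ as the projection onto the $\psi_\mu$-isotypic subspace. It is therefore a central projection, and it cuts out a summand $\End(V_\mu)$. The statement about $\C'$ follows from assertion 2. The proof of Theorem~\ref{main} is complete.

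\section{Final remarks}

Neither part of \eqref{hyp} can be omitted. If we adjoin a central self-adjoint generator to $A$, then $P$ becomes $P\times\R$, and the representations come in continuous families. If instead we impose $x_1^2+x_2^2+x_3^2=1$ on the relations $[x_1,x_2]=i\hbar x_3$ and their cyclic permutations, then $P=S^2$ is compact but has nonzero second cohomology. In that case representations exist only when $\hbar^2(d^2-1)=4$ for some integer $d$. A general form of this obstruction for the sphere is proved in \cite{Haw}.

The normal form of \cite{CM} also allows leaves with finite fundamental group, for which $H$ is disconnected. We expect the theorem to hold there with the irreducible representations of $H$ in place of dominant weights, but we have not proved this.

The leaves of positive dimension in the quantum Euclidean spheres of \cite{HL} are not compact, so they lie outside the theorem. Their representations are infinite dimensional, and they are glued together by nontrivial extensions. It would be interesting to know whether a version of the gap \eqref{gap0}, with control at infinity, would force those extensions from the Poisson structure alone.

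\end{document}
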